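\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\U{\mathcal U}
\def\p{\partial}
\def\hat{\widehat}
\def\tilde{\widetilde}
\def\II{\mathrm{II}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hess}{Hess}

\title[Determination of smooth spacetimes]{Determination of smooth spacetimes from time measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether the time separations between the points of a timelike hypersurface determine a Lorentzian metric that is only smooth. In dimension $1+1$ the hypersurface is a world line in a simply convex set. We prove that the data determine the metric in the open region swept out by the chords of the world line, and this region is optimal. No analyticity, stationarity or smallness is assumed, and the world line is arbitrary. In higher dimensions we determine the metric on one side of the hypersurface when the spacetime has a symmetry of codimension two, such as spherical symmetry. The proof uses Hartogs extension in the twistor space of the geodesic flow. It also gives local boundary rigidity for smooth Riemannian surfaces.
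\end{abstract}

\maketitle

\section{Introduction}

In travel time tomography one looks for a Riemannian metric given the distances between boundary points. The local form of the problem uses only distances near one strictly convex boundary point. Stefanov, Uhlmann and Vasy \cite{SUV} proved that in dimensions three and higher these data determine a smooth metric near that point.

In relativity the distance is replaced by the time separation, the proper time shown by a clock that falls freely between two events. Lassas, Oksanen and Yang \cite{LOY} considered the time separations between the points of a timelike hypersurface $\Sigma$. Under a convexity hypothesis on $\Sigma$ they determined the $C^\infty$-jet of the metric at a point of $\Sigma$. To move away from $\Sigma$ they assumed that the metric is real-analytic. For smooth metrics there is a basic difficulty. Only timelike geodesics are observed, and none of them is conormal to a timelike covector. The linearized problem is therefore not elliptic, and the method of \cite{UV,SUV} does not apply.

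Here we pass from the jet to an open region without analyticity. In dimension $1+1$ we also remove the convexity hypothesis on $\Sigma$, and we recover the metric everywhere the clocks travel. In higher dimensions we obtain a local result for classes of smooth metrics that include time-dependent spherically symmetric ones. We do not solve the problem in higher dimensions without symmetry, and we do not address stability.

The proof uses first integrals of the geodesic flow that extend holomorphically in the direction variable. The main new step, Proposition \ref{prop_cont}, shows that this property continues across a strictly convex curve. It follows that the geodesics through a point of one spacetime bound a holomorphic disc in the twistor space of the other, and such a disc must come from a point.

\subsection{Previous literature}

Andersson, Dahl and Howard \cite{ADH} studied Lorentzian surfaces with spacelike boundary and proved rigidity of flat models. Stationary metrics were treated by Uhlmann, Yang and Zhou \cite{UYZ} near the flat one, and by Stefanov \cite{St1} near generic simple ones. The closest successors of \cite{LOY} are due to Stefanov \cite{St2}, who uses lightlike scattering data, and to Yi and Zhang \cite{YZ}, who prove time separation and scattering rigidity with non-convex boundaries in dimensions at least three. In both papers the interior is reached through real-analyticity. For uniqueness from wave equation data, which is a different problem, see \cite{ORS}.

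Simple Riemannian surfaces are boundary rigid by Pestov and Uhlmann \cite{PU}. Their proof needs the data on the entire boundary, while the local results \cite{UV,SUV} exclude dimension two.

Several of our tools are borrowed. The description of points of a surface by holomorphic discs attached to its space of geodesics is due to LeBrun and Mason \cite{LM}. Bohr and Paternain \cite{BP} introduced transport twistor spaces in inverse problems. For Riemannian metrics, first integrals like those of Lemma \ref{lem_zeta} were constructed by Bohr, Monard and Paternain \cite{BMP}. Like theirs, our construction uses the normal operator as in \cite{PU}. The proof of Proposition \ref{prop_cont} combines the approximation scheme of Baouendi and Treves \cite{BT}, an edge-of-the-wedge argument, and propagation along a complex curve in the manner of Hanges and Treves \cite{HT}. The jet arguments in Lemma \ref{lem_jet} follow \cite{LSU,SU,LOY}. We prove the versions that we need.

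\section{Statement of the results}

Smooth means $C^\infty$. A time-oriented Lorentzian manifold $(\U,g)$ is called simply convex if it is a normal neighborhood of each of its points. Every point of a Lorentzian manifold has such a neighborhood. The time separation $d(x,y)$ is the length of the geodesic in $\U$ from $x$ to $y$ if this geodesic is future-pointing and timelike, and is zero otherwise.

Let $\dim\U=2$, let $I$ be an open interval, and let $c:I\to\U$ be a smooth future-pointing timelike curve. For $a<b$, the \emph{chord} $\gamma_{ab}:[0,1]\to\U$ is the geodesic from $c(a)$ to $c(b)$. If it meets $c$ only at its ends, then the chord and the arc $c([a,b])$ enclose an open topological disc, which we call a \emph{lens}. Let $\Omega$ be the union of all lenses. Every chord lies in $\overline\Omega\cup c(I)$, and $\Omega$ is empty only if $c$ runs along a geodesic. Objects associated with a second spacetime carry a tilde.

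\begin{theorem}\label{thm_main}
Let $(\U,g)$ and $(\tilde\U,\tilde g)$ be smooth simply convex Lorentzian surfaces. Let $c:I\to\U$ and $\tilde c:I\to\tilde\U$ be smooth future-pointing timelike curves such that
\[
d(c(a),c(b))=\tilde d(\tilde c(a),\tilde c(b)),\qquad a,b\in I.
\]
Then there is an isometry $F$ of $(\Omega,g)$ onto $(\tilde\Omega,\tilde g)$ satisfying
\begin{equation}\label{F_chords}
F(\gamma_{ab}(\tau))=\tilde\gamma_{ab}(\tau)\quad\text{whenever }\gamma_{ab}(\tau)\in\Omega.
\end{equation}
On each lens, $F$ extends smoothly to the open arc by $c(s)\mapsto\tilde c(s)$. If $\Omega\ne\emptyset$, then the $C^\infty$-jets of $g$ and $\tilde g$ in suitably oriented Fermi coordinates agree along the whole of the curves.
\end{theorem}

The last assertion gives the jet determination of \cite[Theorem 1]{LOY} in dimension $1+1$, for every world line that is not a geodesic.

In dimension $1+n$, $n\ge2$, we consider smooth Lorentzian metrics
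\begin{equation}\label{sym}
g=q+h_{ij}(z)\,dy^idy^j,\qquad (z,y)\in Q\times\R^{n-1},
\end{equation}
where $q$ is a Lorentzian or Riemannian metric on a surface $Q$. We write $\II$ for the second fundamental form with values in the normal bundle. One-sided neighborhoods include the part of the curve that bounds them.

\begin{theorem}\label{thm_sym}
Let $g$ and $\tilde g$ have the form \eqref{sym}. Let $c$ and $\tilde c$ be smooth embedded curves in $Q$ and $\tilde Q$ such that $\Sigma=c\times\R^{n-1}$ and $\tilde\Sigma=\tilde c\times\R^{n-1}$ are timelike. Suppose that $(c(s),y)\mapsto(\tilde c(s),y)$ preserves the time separations, taken in simply convex neighborhoods, of the points of $\Sigma$ near $x_0=(c(0),0)$. Let $\xi\in T_{x_0}\Sigma$ be timelike with $\II(\xi,\xi)\ne0$.

Then there is a diffeomorphism $F$ from a one-sided neighborhood of $c(0)$, on the side to which $\II(\xi,\xi)$ points, onto a one-sided neighborhood of $\tilde c(0)$, such that $F\circ c=\tilde c$ and $(F\times\mathrm{id})^*\tilde g=g$.
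\end{theorem}

When $q$ is Riemannian, this rests on the two-dimensional counterpart of the local theorem of \cite{SUV}.

\begin{theorem}\label{thm_riem}
Let $c$ and $\tilde c$ be smooth embedded curves in smooth Riemannian surfaces, and let the geodesic curvature of $c$ be nonzero at $c(0)$. Suppose that the distance from $c(a)$ to $c(b)$ equals that from $\tilde c(a)$ to $\tilde c(b)$ for all $a,b$ near $0$. Then the geodesic curvature of $\tilde c$ is nonzero at $\tilde c(0)$, and $c(s)\mapsto\tilde c(s)$ extends to an isometry between one-sided neighborhoods of $c(0)$ and $\tilde c(0)$, on the sides containing the short chords.
\end{theorem}

\section{Examples}

\subsection{An accelerated observer}

Suppose that an observer releases clocks and reads each of them on meeting it again. The readings are the data of Theorem \ref{thm_main}. In the Minkowski plane with coordinates $(t,x)$, the world line $c(s)=(\sinh s,\cosh s)$ has
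\[
d(c(a),c(b))=2\sinh\tfrac{b-a}2\quad(a<b),\qquad \Omega=\{x>\sqrt{1+t^2}\}.
\]
Every smooth simply convex surface in which some observer obtains these readings contains an isometric copy of this unbounded flat region.

\subsection{Optimality of the region}

Perturb $g$ in a compact set disjoint from $\overline\Omega\cup c(I)$, keeping $\U$ simply convex. All chords remain geodesics of the same length, so the data do not change. Thus the data carry no information on such perturbations.

\subsection{Spacetimes with symmetry}

The class \eqref{sym} contains Gowdy spacetimes, Einstein--Rosen waves, stationary axisymmetric metrics in Weyl--Papapetrou form away from the axis, and, locally, all static metrics in dimension $1+2$. No field equations are imposed. Spherically symmetric spacetimes are covered by the case $Y=S^{n-1}$ of the following result.

\begin{corollary}
Theorem \ref{thm_sym} remains true if $\R^{n-1}$ is replaced by a Riemannian manifold $(Y,h_0)$ with a base point, and the two metrics are the warped products $q+r(z)^2h_0$ and $\tilde q+\tilde r(z)^2h_0$, with $q,\tilde q$ Lorentzian and $r,\tilde r>0$.
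\end{corollary}

\begin{proof}
Take a short unit speed geodesic $\sigma$ through the base point such that $\xi$ is tangent to $Q\times\sigma$. The submanifolds $Q\times\sigma$ and $\tilde Q\times\sigma$ are totally geodesic, and their metrics have the form \eqref{sym} with $n=2$. Theorem \ref{thm_sym}, whose hypotheses are local, gives $F^*\tilde q=q$ and $\tilde r\circ F=r$.
\end{proof}

\section{Continuation of holomorphic first integrals}

In this section $g$ is a smooth metric of either signature near the origin of $\R^2=\C$. We write $z=t+ix$, $B_R=\{|z|<R\}$ and $\D=\{\omega\in\C:|\omega|<1\}$. Parametrize the geodesics by Euclidean arc length, with tangent $e^{i\theta}$. They are the projections of the orbits of
\[
X=e^{i\theta}\p_z+e^{-i\theta}\p_{\bar z}+\kappa\,\p_\theta,\qquad
\kappa=\sum_{j=\pm1,\pm3}\kappa_j(z)e^{ij\theta}.
\]
Here $-\kappa$ is the Euclidean product of $ie^{i\theta}$ with $\Gamma_z(e^{i\theta},e^{i\theta})$, where $\Gamma$ denotes the Christoffel symbols.

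By a \emph{first integral} we mean a complex $C^4$ function $u(z,\theta)$ that is $\pi$-periodic in $\theta$ and satisfies $Xu=0$. We put $\omega=e^{2i\theta}$, use $\theta$ and $\omega$ interchangeably, and write
\[
u=\sum_{k\in\mathbb Z}u_k(z)\omega^k,\qquad u^+=\sum_{k\ge0}u_k(z)\omega^k.
\]
Termwise differentiation shows that the $C^{m-2}$ norm of $u^+$ for $|\omega|\le1$ is bounded by a constant times the $C^m$ norm of $u$. We say that $u$ is \emph{holomorphic at} $z$ if $u_k(z)=0$ for all $k<0$. In that case we identify $u(z,\cdot)$ with $u^+(z,\cdot)$ on $\overline\D$. When $\kappa=0$, the components of
\[
\zeta^0=(\omega,\ z-\bar z\omega)
\]
are first integrals that are holomorphic everywhere.

\begin{lemma}\label{lem_zeta}
Let $\eta>0$. After pulling $g$ back by $z\mapsto\epsilon z$ with $\epsilon>0$ small enough, there is a pair $\zeta=(\zeta_1,\zeta_2)$ of first integrals, holomorphic at all points of $B_1$, with $\|\zeta-\zeta^0\|_{C^2(B_1\times\overline\D)}<\eta$.
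\end{lemma}

\begin{proof}
The dilation replaces $\kappa$ by $\epsilon\kappa(\epsilon z,\theta)$. Multiply this by a function in $C_0^\infty(B_2)$ equal to $1$ on $B_1$. The resulting fields $X_\epsilon$ are smooth in $\epsilon$, and $X_0$ is the flat one. For small $\epsilon$, the projection $\gamma^\epsilon_{z,\theta}(s)$ of an orbit starting over $B_1$ is outside $\overline B_2$ when $|s|\ge4$.

Let $u$ be a first integral of $X_\epsilon$ over $B_1$. Then $X_\epsilon u^+$ has only odd modes $\ge-1$ in $\theta$, while $X_\epsilon(u^+-u)$ has only odd modes $\le1$. The two are equal, so
\[
X_\epsilon u^+=a_+e^{i\theta}+a_-e^{-i\theta},\quad
a_+=2i\kappa_3u_{-1},\quad a_-=\p_{\bar z}u_0+2i\kappa_{-3}u_1,
\]
where the $\kappa_j$ now belong to $X_\epsilon$. Define $P_\epsilon u=\p_za_--\p_{\bar z}a_+$. If $P_\epsilon u=0$, then $a_+dz+a_-d\bar z=d\psi$ with $\psi(0)=0$, and $u^+-\psi$ is annihilated by $X_\epsilon$.

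To solve $P_\epsilon u=0$ we use the first integrals
\[
I_\epsilon\phi(z,\theta)=\int_\R\phi(\gamma^\epsilon_{z,\theta}(s))\,ds,\qquad \phi\in H^8_0(B_2)\subset C^6.
\]
For $|s|\le5$ write $\gamma^\epsilon_{z,\theta}(s)-z=sv$, where $v$ is smooth and close to $e^{i\theta}$. The substitution $r=s|v|$, $\vartheta=\arg v$ is close to the identity and gives, on $B_1$,
\[
(I_\epsilon\phi)_k(z)=\int_0^{2\pi}\!\!\int_\R A_{k,\epsilon}(z,r,\vartheta)\,\phi(z+re^{i\vartheta})\,dr\,d\vartheta .
\]
The amplitude is smooth in all variables, including $\epsilon$, and may be taken compactly supported in $(z,r)$. The symbol of this operator is $\iint A_{k,\epsilon}e^{ir\xi\cdot(\cos\vartheta,\sin\vartheta)}dr\,d\vartheta$. It and its $z$-derivatives are bounded by
\[
C\int_0^{2\pi}(1+|\xi||\cos\vartheta|)^{-2}d\vartheta\le C'(1+|\xi|)^{-1}.
\]
Taking the Fourier transform in $z$ and using Young's inequality, we see that the operator maps $H^8$ to $H^9$, with norm controlled by finitely many derivatives of the amplitude. Hence $P_\epsilon I_\epsilon\to P_0I_0$ in the norm of operators $H_0^8(B_2)\to H^7(B_1)$.

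Since $(I_0\phi)_0$ is a constant times $|z|^{-1}*\phi$, the operator $P_0I_0$ is a nonzero multiple of $(-\Delta)^{1/2}$. It is onto. Indeed, for $f\in H^{-7}$ supported in $\overline B_1$, ellipticity gives
\[
\|f\|_{H^{-7}}\le C\|(-\Delta)^{1/2}f\|_{H^{-8}(B_2)}+C\|f\|_{H^{-8}},
\]
so the adjoint has closed range. The adjoint is also injective: $(-\Delta)^{1/2}f$ is real-analytic outside $\overline B_1$, so if it vanishes on $B_2$ it vanishes everywhere. Thus the $P_\epsilon I_\epsilon$ have uniformly bounded right inverses for small $\epsilon$.

Let $u^0$ be a component of $\zeta^0$. Compose it with the flow of $X_\epsilon$ for time $-5$, and average over $\theta\mapsto\theta+\pi$, a map that sends $X_\epsilon$ to $-X_\epsilon$. This gives first integrals $u^\epsilon$ over $B_1$ converging to $u^0$ in $C^\infty$. As $P_0u^0=0$, there are $\phi_\epsilon\to0$ such that $u=u^\epsilon+I_\epsilon\phi_\epsilon$ satisfies $P_\epsilon u=0$. Then $u\to u^0$ in $C^6$ and $a_\pm\to0$ in $C^5$. Therefore $u^+-\psi\to u^0$ in $C^4(B_1\times\overline\D)$.
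\end{proof}

From now on $\eta$ is a sufficiently small absolute constant. We record two consequences.

First, on functions holomorphic in $\omega$ the field $e^{i\theta}X$ acts as
\[
L=\p_{\bar z}+\omega\p_z+b(z,\omega)\p_\omega,
\]
where $b=2i\omega e^{i\theta}\kappa$ is a polynomial in $\omega$. If a first integral $u$ is holomorphic over an open set $O\subset B_1$, then $Lu=\p_{\bar\omega}u=0$ on $O\times\overline\D$, since $Lu$ is holomorphic in $\omega$ and vanishes on the circle. The forms $d\zeta_1,d\zeta_2$ are independent, so they span the annihilator of $L$ and $\p_{\bar\omega}$. By continuity,
\begin{equation}\label{closed}
du^+\wedge d\zeta_1\wedge d\zeta_2=0\quad\text{on }\overline O\times\overline\D,
\end{equation}
wherever $u$ and $\zeta$ are defined. For $|\omega|<1$ the fields $L,\p_{\bar\omega}$ and their conjugates are independent. Thus $\zeta$ is a local diffeomorphism on $B_1\times\D$, and we use it to make $B_1\times\D$ a complex surface. The fibers $\{z\}\times\D$ are complex curves, and $u$ is a holomorphic function on $O\times\D$.

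Second, the surface $j(\theta,r)=(ire^{i\theta},\theta)$ is transversal to $X$ near $r=0$. For small $z$, the orbit of $(z,\theta)$ therefore meets it at a nearby point $j(p)$. This defines a smooth submersion $p=p(z,\theta)\in\R^2$ that labels the local orbits, and $p(0,\theta)=(\theta,0)$. Note that
\begin{equation}\label{flatN}
\zeta^0(j(\theta,r))=(e^{2i\theta},\,2ire^{i\theta}).
\end{equation}

Now let $\rho$ be a smooth real function such that
\begin{equation}\label{convex}
\rho=x+O(|z|^2),\qquad \Hess_g\rho(\p_t,\p_t)<0\ \text{ at }0,
\end{equation}
and put $E=\{\rho<0\}$. The geodesic tangent to $\p_t$ at $0$ lies in $E$ shortly before and shortly after $0$.

\begin{proposition}\label{prop_cont}
Let $u$ be a first integral defined for $z$ near $0$ and all $\theta$. If $u$ is holomorphic at the points of $E$ near $0$, then it is holomorphic at all points near $0$.
\end{proposition}

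\begin{proof}
The statement is invariant under dilations, so we may use Lemma \ref{lem_zeta}. We approximate $u$ by functions $G_\lambda$, $\lambda\ge1$, that are holomorphic for $\omega$ in an annulus, and then enlarge step by step the set on which they are bounded. Here ``bounded'' always means uniformly in $\lambda$.

\emph{Step 1: Approximation.} For $z\in B_1$ and $0\le\Im\theta\le1$, define $Z=(Z_1,Z_2)$ by
\[
Z_1=\theta+\frac1{2i}\log\frac{\zeta_1}{\omega},\qquad Z_2=\frac{\zeta_2e^{-iZ_1}}{2i}.
\]
Locally $Z$ is a biholomorphic function of $\zeta$. Let $Y=Z\circ j$ on a thin strip $\R\times(-r_0,r_0)$. By \eqref{flatN}, $Y'$ is within $C\eta$ of the identity. With the notation $W^2=W_1^2+W_2^2$, it follows that
\begin{equation}\label{gauss}
\Re\,(Y(p)-Y(p'))^2\ge\tfrac12|p-p'|^2.
\end{equation}
Take an even $\chi\in C_0^\infty(-r_0,r_0)$ equal to $1$ near $0$, and set
\[
G_\lambda(z,\theta)=\frac\lambda\pi\int e^{-\lambda(Z(z,\theta)-Y(p))^2}\chi(p_2)\,u(j(p))\det Y'(p)\,dp .
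\]
This is an entire function of $Z$. It is $\pi$-periodic in $\theta$, because $\theta\mapsto\theta+\pi$ sends $Z$ to $(Z_1+\pi,-Z_2)$ and $p\mapsto(p_1+\pi,-p_2)$ does the same to $Y$.

For real $\theta$ and small $z$ we have $Z=Y(p(z,\theta))$ and $u=u(j(p(z,\theta)))$. Substitute $p=p(z,\theta)+\lambda^{-1/2}v$. Using \eqref{gauss} and the identity $\int e^{-(Av)^2}\det A\,dv=\pi$, valid for complex matrices $A$ near the identity, we get
\begin{equation}\label{approx}
G_\lambda\to u\quad\text{uniformly for $z$ near $0$ and $\theta$ real.}
\end{equation}

\emph{Step 2: Bounds over transversal arcs.} Let $z_0$ be near $0$ and let $\theta_0$ be real. Let $\alpha_e$, $0\le e\le e_0$, be a smooth family of arcs in $\overline E$ such that $\alpha_0$ passes through $z_0$ transversally to $e^{i\theta_0}$. We claim that $G_\lambda$ is bounded on the set of $(z,\theta)$ near $(z_0,\theta_0)$ with $\Im\theta\ge0$, $z\in\alpha_e$ and $e$ small.

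By transversality, there are a ball $O$ around $p(z_0,\theta_0)$, on which $\chi(p_2)=1$, and maps $j_e:O\to\alpha_e\times\R$, smooth in $e$, that invert $p$ near $(z_0,\theta_0)$. On $O$ we have $Y=Z\circ j_e$ and $u\circ j=u\circ j_e$. So the contribution of $O$ to $G_\lambda(z,\theta)$ is the integral over $j_e$ of the form
\[
\frac\lambda\pi e^{-\lambda(W-Z)^2}u^+\,dZ_1\wedge dZ_2,\qquad W=Z(z,\theta)\text{ fixed}.
\]
By \eqref{closed}, its exterior derivative vanishes over $\overline E$. Choose $\psi\in C_0^\infty(O)$ with $0\le\psi\le1$ and $\psi=1$ near the center. By Stokes' theorem we may replace $j_e$ by $j_e+(0,iy\psi)$ for small $y\ge0$. This changes $Y$ by $O(y)$ in $C^1$, so \eqref{gauss} still holds with $\frac14$ in place of $\frac12$. If $(z,\theta)$ lies on the new contour, with parameter $p'$, then
\[
|G_\lambda(z,\theta)|\le C\lambda\int e^{-\lambda|p-p'|^2/4}dp\le C'.
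\]
These contours cover the set in the claim.

\emph{Step 3: Bounds near the tangent direction.} Let $\Lambda$ be the part $|t|\le t_0$ of the orbit through $(z,\theta)=(0,0)$. Take $t_0>0$ so small that both ends of $\Lambda$ lie over $E$, that Steps 1 and 2 apply there, and that $\p_\theta p_1>\frac12$ on $\Lambda$. Near $\Lambda$ we use the coordinates $t$, $p=p(z,\Re\theta)$ and $y=\Im\theta$. Let
\[
V=\{|t|\le t_0,\ |p|\le\delta_0,\ 0\le y\le\delta_0\}.
\]
For small $\delta_0$, the $G_\lambda$ are bounded on the face $y=0$ by Step 1, and on the faces $t=\pm t_0$ by Step 2.

Put $W=Y'(0)^{-1}(Z-Y(0))$. On $y=0$ this is a function of $p$, tangent to the identity at $0$. The Cauchy--Riemann equation in $\theta$ gives
\[
W=p+iy\,\p_\theta p+O(|p|^2+y^2).
\]
Thus $\Im W_1\ge y/2-C(|p|^2+y^2)$ and $\Re W^2\ge|p|^2/2-Cy^2$. Choosing $N$ large and then $\delta_0$ small, we find that $S=-iW_1+NW^2$ satisfies
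\[
\Re S\ge y/4+|p|^2\ \text{ on }V,\qquad S=0\ \text{ on }\Lambda.
\]
If an interior point $w$ of $V$ is close enough to $(0,0)$, then the compact set $\{S=S(w)\}\cap V$ meets $\p V$ only in the three faces above. In the interior of $V$ it is a complex analytic curve, with no compact irreducible component since $\zeta$ is locally injective. By the maximum principle on analytic sets \cite{Ch}, $|G_\lambda(w)|$ is at most the maximum of $|G_\lambda|$ on those faces.

So $G_\lambda$ is bounded for all $(z,\omega)$ near $(0,1)$ with $|\omega|\le1$. At each of the other real directions, apply Step 2 with $z_0=0$ and $\alpha_e\subset\{\rho=-e\}$. By compactness of the circle, there is an annulus $\mathcal A=\{r_1<|\omega|<1\}$ such that
\begin{equation}\label{boundE}
G_\lambda\ \text{ is bounded for $z\in E$ near $0$ and }\omega\in\mathcal A.
\end{equation}

\emph{Step 4: Propagation along the fiber over $0$.} The map $\zeta_1(0,\cdot)$ is $C^1$-close to the identity, hence injective on $\D$. Near $\{0\}\times\D$ define the holomorphic functions
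\[
w_1=\zeta_1(0,\cdot)^{-1}\circ\zeta_1,\qquad w_2'=\zeta_2-\zeta_2(0,w_1).
\]
On $z=0$ we have $w_1=\omega$ and $w_2'=0$. The equation $Lw_2'=0$ then gives $w_2'=A(\omega)(z-\omega\bar z)+O(|z|^2)$ with $A$ holomorphic. Since $(w_1,w_2')$ are local coordinates, $A$ has no zeros. Put $w_2=w_2'/(A(w_1)(1-w_1))$. Then $(w_1,w_2)$ is a holomorphic chart near $\{0\}\times\{|\omega|\le r\}$ for each $r<1$. In it, $|z|\le C|w_2|$ and
\begin{equation}\label{w2}
\Im w_2=\frac{1-|\omega|^2}{|1-\omega|^2}\,x+O(|z|^2).
\end{equation}

Let $\mathcal B$ be the set of $\omega\in\mathcal A$ such that $G_\lambda$ is bounded in a full neighborhood of $(0,\omega)$. It is open, and nonempty by Step 3. Let $\omega_*\in\mathcal A\cap\overline{\mathcal B}$, and choose a closed disc $D\subset\mathcal A$ centered at $\omega_*$ whose boundary meets $\mathcal B$. By Runge's theorem there is a polynomial $f$ with $f(\omega_*)=0$ and $\Im f<-2$ on $\p D\setminus\mathcal B$. Consider the holomorphic discs
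\[
w_2=\delta(f(w_1)+e),\qquad w_1\in D,
\]
where $e\in\C$, $|e|\le1$. The set $\p D\cap\{\Im f\ge-2\}$ is compact in $\mathcal B$, so for small $\delta>0$ the $G_\lambda$ are bounded at the corresponding boundary points. At the other boundary points $\Im w_2\le-\delta$ and $|z|\le C\delta$. By \eqref{w2} these lie over $E$ for small $\delta$, and \eqref{boundE} applies. Fix such a $\delta$. The maximum principle bounds $G_\lambda$ on the union of the discs, which is a neighborhood of $(0,\omega_*)$. Hence $\omega_*\in\mathcal B$, and so $\mathcal B=\mathcal A$.

\emph{Step 5: Filling in the fibers.} Fix $r_1<r<r_2<r_3<1$. By Step 4, there is a disc $B$ around $0$ such that $G_\lambda$ is bounded on $B\times\{|\omega|=r\}$. By \eqref{approx} and the three circles theorem, $G_\lambda$ converges locally uniformly on $B\times\{r<|\omega|\le1\}$. The limit $G$ is holomorphic in the interior and equals $u$ on $|\omega|=1$. By boundary uniqueness in $\omega$, we have $G=u^+$ over $E\cap B$.

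Choose $\delta>0$ such that the chart $w$ covers $\{|w_1|\le r_3,\ |w_2|\le3\delta\}$ and $G$ is defined on the part where $|w_1|\ge r_2$. If $z_1\in E$ is close to $0$, its fiber is a holomorphic graph $w_2=f(w_1)$ over $|w_1|\le r_3$, with $|f|<\delta$. For small $\delta_1>0$, the functions $G$ and $u^+$ together define a holomorphic function on the Hartogs figure
\[
\{r_2<|w_1|<r_3,\ |w_2-f|<2\delta\}\ \cup\ \{|w_1|<r_3,\ |w_2-f|<\delta_1\}.
\]
It extends to $\{|w_1|<r_3,\ |w_2-f|<2\delta\}$. This set contains $\{z\}\times\{|\omega|\le(r_2+r_3)/2\}$ for all $z$ near $0$. For these $z$, the function $u(z,\cdot)$ therefore extends holomorphically to $\D$.
\end{proof}

\section{Local determination of the metric}

\begin{proposition}\label{prop_local}
Let $g$ and $\hat g$ be smooth metrics near $0\in\R^2$, let $\rho$ satisfy \eqref{convex}, and suppose that $g=\hat g$ on $E=\{\rho<0\}$. Assume the following.
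\begin{itemize}
\item[(S)] For every small $T>0$ and every $g$-geodesic $\gamma$ with $(\gamma(0),\dot\gamma(0))$ close enough to $(0,\p_t)$, there is a $\hat g$-geodesic on $[-T,T]$ with the same position and velocity as $\gamma$ at both $-T$ and $T$.
\end{itemize}
Then there is a smooth diffeomorphism $F$ near $0$ with $F=\mathrm{id}$ on $E$ and $F^*\hat g=g$.
\end{proposition}

\begin{proof}
After a dilation, let $\hat\zeta$ be given by Lemma \ref{lem_zeta} for $\hat g$. Replacing $\rho$ by $\rho-N\rho^2$, we may assume that $\Hess_g\rho$ is negative definite near $0$. Then $\rho$ is strictly concave along all $g$-geodesics there. Fix a small $T$.

\emph{Step 1: Matching all geodesics near $0$.} Let $\gamma_{z,\theta}$ be the affinely parametrized $g$-geodesic with initial data $(z,e^{i\theta})$. By concavity, $\gamma_{0,\theta}(-T)\in E$ for $\theta\in[0,\pi]$, and $\gamma_{0,\theta}(T)\in E$ for $\theta\in[-\pi,0]$. For small $z$, let $\hat\gamma_{z,\theta}$ be the $\hat g$-geodesic with the same position and velocity as $\gamma_{z,\theta}$ at time $-T$ if $\theta$ is near $[0,\pi]$, and at time $T$ if $\theta$ is near $[-\pi,0]$. By (S) and its time reversal, the two definitions agree near $\theta=0$ and near $\theta=\pm\pi$.

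Thus $\hat\gamma_{z,\theta}$ is smooth in $(z,\theta)$, and it is reversed by $\theta\mapsto\theta+\pi$. It remains the same unparametrized geodesic when $(z,\theta)$ moves along an orbit of $X$, because the matching takes place in $E$. If $z\in\overline E$, then by concavity one half of $\gamma_{z,\theta}$ stays in $\overline E$. Away from the overlaps, the sign of $d\rho(e^{i\theta})$ shows that this is true of the half used in the definition. Since the connections agree on $\overline E$, the geodesic $\hat\gamma_{z,\theta}$ has initial data $(z,e^{i\theta})$ when $z\in\overline E$.

Let $u(z,\theta)\in\C^2$ be the value of $\hat\zeta$ along $\hat\gamma_{z,\theta}$. Its components are first integrals for $g$, and $u=\hat\zeta$ over $\overline E$. By Proposition \ref{prop_cont}, $u(z,\cdot)$ is a holomorphic disc for every $z$ near $0$.

\emph{Step 2: Each disc comes from a point.} To a holomorphic disc $f=(f_1,f_2)$ assign $(f(0),\Im f_1'(0))\in\C^2\times\R$. Apply this to the discs
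\[
\omega\mapsto\hat\zeta\Big(z',\frac{e^{i\tau}\omega+a}{1+\bar ae^{i\tau}\omega}\Big),\qquad (z',a,\tau)\in\C^2\times\R\text{ small}.
\]
With $\zeta^0$ in place of $\hat\zeta$ the result is $(a,\,z'-\overline{z'}a,\,(1-|a|^2)\sin\tau)$, which has invertible differential at $0$. The same holds for $\hat\zeta$, as $\eta$ is small. Since $u(0,\cdot)=\hat\zeta(0,\cdot)$, the inverse function theorem gives a point $F(z)$ and a M\"obius map $m_z$, continuous in $z$, such that
\[
(f_1,f_2)(\omega):=u(z,\omega)-\hat\zeta(F(z),m_z(\omega))
\]
vanishes at $\omega=0$ and has $f_1'(0)$ real. By local uniqueness, $F(z)=z$ and $m_z=\mathrm{id}$ for $z\in\overline E$. Parseval's identity on the circle gives
\begin{equation}\label{parseval}
\|\Re(\bar\omega f_1)\|^2\ge\tfrac12\|f_1\|^2,\qquad \|f_2+\omega\bar f_2\|^2=2\|f_2\|^2.
\end{equation}

On the other hand, for $\omega=e^{2i\theta}$ we have $f(\omega)=\hat\zeta(j(p))-\hat\zeta(j(p'))$. Here $p$ and $p'$ label two $\hat g$-orbits, and both tend to $(\theta,0)$ uniformly as $z\to0$. The differential of \eqref{flatN} at $(\theta,0)$ is $v\mapsto(2i\omega v_1,2ie^{i\theta}v_2)$. It doubles lengths, and its image is annihilated by $\Re(\bar\omega f_1)$ and $f_2+\omega\bar f_2$. Hence, for small $z$,
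\[
|p-p'|\le|f|,\qquad |\Re(\bar\omega f_1)|+|f_2+\omega\bar f_2|\le C\eta|f|
\]
on the circle, with $C$ an absolute constant. Together with \eqref{parseval} this forces $f=0$, and then $p=p'$. Thus $F(z)$ lies on $\hat\gamma_{z,\theta}$ for every $\theta$.

In particular, $F(z)$ is the transversal intersection of $\hat\gamma_{z,0}$ and $\hat\gamma_{z,\pi/2}$, so $F$ is smooth. It is the identity on $E$, hence a diffeomorphism near $0$. It maps $g$-geodesics to unparametrized $\hat g$-geodesics.

\emph{Step 3: From geodesics to the metric.} We use the classical integral of Dini and Painlev\'e. The metrics $g$ and $g'=F^*\hat g$ have the same unparametrized geodesics, so
\[
\nabla'_vw-\nabla_vw=\phi(v)w+\phi(w)v
\]
for a one-form $\phi$. Taking the trace gives $\phi=\frac16d\log J$, where $J=\det g'/\det g$. Along a $g$-geodesic, the derivative of $g'(\dot\gamma,\dot\gamma)$ is $4\phi(\dot\gamma)g'(\dot\gamma,\dot\gamma)$. Therefore $J^{-2/3}g'(\dot\gamma,\dot\gamma)$ is constant, and it equals $g(\dot\gamma,\dot\gamma)$ if $\gamma$ meets $E$. At each point near $0$ this happens for an open set of velocities. So $J^{-2/3}g'=g$ near $0$. Taking determinants gives $J=1$, and hence $g'=g$.
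\end{proof}

\section{Determination of the region swept by the chords}

We work in the setting of Theorem \ref{thm_main}. In a simply convex set, two points joined by a future-pointing timelike curve are joined by a future-pointing timelike geodesic, and this geodesic is the longest such curve \cite[Ch.\ 5 and 14]{O}. In normal coordinates at a point $o$, the set $\U$ is star-shaped and the chronological future $I^+(o)$ is its intersection with the open future cone.

In dimension two it follows that $\U$ is a plane, that maximal geodesics leave every compact set, and that two distinct ones meet at most once, transversally. Each maximal geodesic divides $\U$ into two geodesically convex open halves. If a lens has lower vertex in $I^+(o)$, then its closure lies in $I^+(o)$, because this set is simply connected and contains the boundary of the lens. The same holds for the past. In particular, $c$ does not meet any lens.

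\subsection{Directions of the chords and the jet}

Since $d(c(a),c(a+s))/s$ tends to the speed of $c$ as $s\to0^+$, we may parametrize both curves by proper time. Orient the surfaces, let $\nu$ be the unit normal pointing to the right of $c$, and write $\nabla_{\dot c}\dot c=k\nu$. For $a\ne b$, write the future unit tangent at $c(a)$ of the geodesic through $c(a)$ and $c(b)$ as
\[
\cosh\beta(a,b)\,\dot c(a)+\sinh\beta(a,b)\,\nu(a).
\]
The vector $\exp_{c(a)}^{-1}(c(b))/(b-a)$ is smooth across $a=b$. Hence $\beta$ is smooth on $I\times I$, with $\beta(a,a)=0$ and $\p_b\beta(a,a)=k(a)/2$.

\begin{lemma}\label{lem_sign}
For a suitable orientation of $\tilde\U$ we have $\tilde\beta=\beta$ and $\tilde k=k$.
\end{lemma}

\begin{proof}
Let $\ell(a,b)=d(c(a),c(b))$ for $a<b$. The first variation formula gives $\p_a\ell=-\cosh\beta(a,b)$ and $\p_b\ell=\cosh\beta(b,a)$. In polar coordinates at $c(a)$ the metric is $-dr^2+J^2d\beta^2$ with $J>0$, and so $\p_b\beta(a,b)=-J^{-1}\sinh\beta(b,a)$. Thus
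\[
\p_a\p_b\ell=J^{-1}\sinh\beta(a,b)\sinh\beta(b,a).
\]
It follows that $\tilde\beta^2=\beta^2$, that $\tilde k^2=k^2$, and that $\beta(a,b)\beta(b,a)$ has the same sign as $\tilde\beta(a,b)\tilde\beta(b,a)$. If $k\equiv0$, then $\beta=\tilde\beta=0$. Otherwise let $I_0=\{k\ne0\}$, on which $e=\tilde k/k=\pm1$ is locally constant.

At a zero of $\beta$ off the diagonal, $c$ is tangent at $c(a)$ to the radial geodesic from $c(b)$, so $\p_a\beta=-k(a)$. By Sard's theorem, $\beta(a,\cdot)$ has only simple zeros for almost every $a\in I_0$. For such $a$, smoothness forces $\tilde\beta(a,\cdot)=e(a)\beta(a,\cdot)$. By continuity this holds for all $a\in I_0$. The pairs with $\beta(a,b)\beta(b,a)\ne0$ are dense in $I_0\times I_0$, and for them $e(a)=e(b)$. So $e$ is constant, and we choose the orientation that makes it $1$. Then $\tilde\beta=\beta$ on $\overline{I_0}\times I$, with the closure taken in $I$.

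Let $I_1$ be the closure of a component of $I\setminus\overline{I_0}$. Then $c(I_1)$ lies on a geodesic. For fixed $b$, the function $\beta(\cdot,b)$ vanishes everywhere or nowhere on $I_1$, according to whether $c(b)$ lies on that geodesic. Since $I_1$ has an endpoint in $\overline{I_0}$, we get $\tilde\beta(\cdot,b)=\beta(\cdot,b)$ on $I_1$ in both cases.
\end{proof}

Let $L_s$ be the linear isometry taking $(\dot c(s),\nu(s))$ to the corresponding frame at $\tilde c(s)$. The chords have equal lengths, so Lemma \ref{lem_sign}, applied to chords and their subchords, gives the following.
\begin{itemize}
\item[(C)] $\gamma_{ab}(\tau)=c(s)$ if and only if $\tilde\gamma_{ab}(\tau)=\tilde c(s)$. In that case $L_s$ maps the velocity of $\gamma_{ab}$ to that of $\tilde\gamma_{ab}$.
\end{itemize}

In the Fermi coordinates $(t,x)\mapsto\exp_{c(t)}(x\nu(t))$ we have $g=-A^{-1}dt^2+dx^2$ with $A(t,0)=1$, and likewise for $\tilde g$.

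\begin{lemma}\label{lem_jet}
If $c$ is not a geodesic, then $\tilde A-A$ vanishes to infinite order on $x=0$.
\end{lemma}

\begin{proof}
Otherwise $\tilde A-A=x^mB$ with $m\ge1$, $B$ smooth, and $B(t,0)\ne0$ on some open interval.

Suppose first that $k(t_0)\ne0$ at a point of this interval. Near $c(t_0)$, timelike geodesics of both metrics have $\ddot x$ of the sign of $-k$. So the interiors of the short chords lie in $\{k(t_0)x>0\}$, where $\tilde A-A$ has a fixed sign. If $\tilde A<A$ there, then a short $g$-chord is $\tilde g$-timelike and is strictly longer for $\tilde g$ than for $g$. This gives $\tilde d>d$ for its ends, a contradiction. The opposite sign is symmetric.

Suppose now that $k=0$ on the interval, and fix $t_0$ in it. The curve $c$ eventually leaves its tangent geodesic at $c(t_0)$. Hence there are $b_j\to b_0\in I\setminus\{t_0\}$ with $0\ne\beta(t_0,b_j)\to0$. Let $f$ be the time separation, in the appropriate order, between $c(b_j)$ and a variable point near $c(t_0)$, and define $\tilde f$ in the same way. The derivatives of these functions at $(t_0,0)$ are bounded uniformly in $j$. On $x=0$ we have $f=\tilde f$ and $f_x=\tilde f_x=\pm\sinh\beta(t,b_j)$. Put $v=\tilde f-f$. Subtracting the eikonal equations $Af_t^2-f_x^2=1$ and $\tilde A\tilde f_t^2-\tilde f_x^2=1$ gives
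\[
(\tilde f+f)_x\,v_x=A(\tilde f+f)_t\,v_t+x^mB\tilde f_t^2.
\]
Since $f_x(t_0,0)\ne0$, induction on the order of vanishing shows that $v=O(x^{m+1})$ near $(t_0,0)$. Applying $\p_x^m$ at this point yields
\[
2f_x\,\p_x^{m+1}v=m!\,Bf_t^2.
\]
The left side tends to $0$ as $j\to\infty$, and $f_t^2\ge1$. So $B(t_0,0)=0$, again a contradiction.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm_main}]
If $c$ is a geodesic, then so is $\tilde c$, and there is nothing to prove. Otherwise the assertion on jets is Lemma \ref{lem_jet}. Let $P$ be a lens with open arc $\alpha=c((a,b))$. By (C), the same parameters define a lens $\tilde P$.

Let $\sigma_0$ be the maximal geodesic containing $\gamma_{ab}$. The arc $\alpha$ is chronologically between $c(a)$ and $c(b)$, so it misses $\sigma_0$. The side of $\sigma_0$ containing $c(s)$ is given by the sign of $\beta(a,s)-\beta(a,b)$, so it is the same in both surfaces. Reversing both orientations if necessary, we assume that $\alpha$ lies in the open half $H$ to the left of $\sigma_0$. Then $P\subset H$, the boundary of $P$ in $H$ is $\alpha$, and near their arcs $P$ and $\tilde P$ are given by $x>0$ in Fermi coordinates.

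\emph{Step 1: Gluing.} Form $\hat H=(H\setminus P)\cup\tilde P$ by gluing along the arcs in Fermi coordinates. By Lemma \ref{lem_jet}, the two metrics define a smooth metric $\hat g$ on $\hat H$. We claim the following.
\begin{itemize}
\item[(G)] Let $\gamma$ be a timelike $g$-geodesic segment in $H$ with both ends outside $\overline P$. Then the $\hat g$-geodesic $\hat\gamma$ with the same initial data exists on the same interval. It equals $\gamma$ at the times when $\gamma\notin\overline P$, and lies in $\tilde P\cup\tilde\alpha$ at the times when $\gamma\in P$.
\end{itemize}
If $\gamma$ is transversal to $\alpha$, it crosses $P$ along finitely many chords. By (C), each corresponding chord in $\tilde\U$ starts into $\tilde P$ and does not meet $\tilde\alpha$ before its end. It lies in the convex set $\tilde H$, hence in $\tilde P$, and it ends with the correct velocity. This proves (G) in the transversal case.

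By Sard's theorem, a general $\gamma$ is a limit of transversal segments $\gamma_j$ with the same initial point. The chords involved have their ends in a fixed compact subarc of $\alpha$. The unit tangents of such chords stay in a compact set, since they tend to the tangent of the curve as the ends merge. So the $\hat\gamma_j$ and their velocities stay in a compact subset of $T\hat H$, and (G) follows by continuous dependence.

Choose $o\in\sigma_0$ in the past of $c(a)$. Take orthonormal normal coordinates $(t,x)$ at $o$ in which $\sigma_0$ is the $t$-axis and
\[
V:=H\cap I^+(o)=\{-t<x<0\}\cap\U.
\]
Every point of $V$ lies on a segment $\gamma$ of a ray from $o$ to which (G) applies. Define $F:V\to\hat H$ by $F(\gamma(s))=\hat\gamma(s)$. This map is smooth and is the identity outside $\overline P$. Let $K\subset\overline P\cap V$ be the support in $V$ of the tensor $F^*\hat g-g$. We show that $K$ is empty.

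\emph{Step 2: Touching $K$ by a strictly convex curve.} Suppose that $K\ne\emptyset$. As $\overline P$ is compact in $I^+(o)$, the function $m=x/t$ attains a minimum $m_*<0$ on $K$. Choose a segment $R=\{m=m_*,\ t_1\le t\le t_2\}\subset V$ whose interior contains all points of $\overline P$ on this ray.

Geodesics $C^1$-close to $R$ are graphs $m(t)$ that solve a smooth second order equation. Constants are solutions, so $|m''|\le C|m'|$. Fix $N>C$ and put $\mu=m-\delta e^{Nt}$ with $\delta>0$. At a critical point of $\mu$ along such a geodesic, $m'=\delta Ne^{Nt}$, and so
\begin{equation}\label{mu}
\mu''\le\delta Ne^{Nt}(C-N)<0.
\end{equation}

For small $\delta$, the function $\mu$ attains its minimum over $K$ at a point $z_0$ with $m(z_0)=m_*+O(\delta)$. The geodesic $\sigma$ tangent at $z_0$ to the level set of $\mu$ has $m'=O(\delta)$ there. So for small $\delta$ it is $C^1$-close to $R$ on $[t_1,t_2]$, it is timelike, and its ends are outside $\overline P$. By \eqref{mu}, $z_0$ is the only critical point of $\mu$ on $\sigma$, and it is a strict maximum. Hence $\sigma$ meets $K$ only at $z_0$.

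Put $\rho=\mu-\mu(z_0)$ and $g'=F^*\hat g$. The set $E=\{\rho<0\}$ misses $K$, so $g'=g$ on $\overline E$. In particular, $F$ is a diffeomorphism near $z_0$ and $g'$ is a metric there. By \eqref{mu}, condition \eqref{convex} holds in suitable coordinates centered at $z_0$.

\emph{Step 3: Removing the touching point.} We check (S) for $g$ and $g'$. Parametrize $\sigma$ affinely with $\sigma(0)=z_0$, fix a small $T$, and let $\gamma$ be a geodesic close to $\sigma$. The two parts of $\gamma$ with parameter outside $(-T,T)$ miss $K$. On each of them $F\circ\gamma$ is a $\hat g$-geodesic that equals $\gamma$ near the outer end. By (G), $F\circ\gamma=\hat\gamma$ on both parts. On $[-T,T]$ the curve $\hat\gamma$ is close to the $\hat g$-geodesic $F\circ\sigma$, so we can apply the local inverse of $F$ to it. This gives the $g'$-geodesic required in (S).

By Proposition \ref{prop_local}, there is a diffeomorphism $f$ near $z_0$ with $f^*g'=g$ and $f=\mathrm{id}$ on $E$. By the definition of $F$, a ray $\gamma$ from $o$ is an affinely parametrized geodesic of both $g$ and $g'$. Since $\mu$ decreases strictly along rays, each ray passing close to $z_0$ enters $E$ nearby. Thus $f\circ\gamma$ and $\gamma$ are $g'$-geodesics that agree on an interval, and they coincide. So $f=\mathrm{id}$ and $g'=g$ near $z_0$, contradicting $z_0\in K$.

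\emph{Step 4: Assembling the lenses.} We have shown that $F$ is a local isometry on $V$. It is an open map, so (G) gives $F(P)\subset\tilde P$. At $c(s)\in\alpha$ it takes the value $\tilde c(s)$ and has differential $L_s$.

Let any chord of $c$ pass through a point $z\in P$. It meets $\sigma_0$ at most once, and its ends are not in $P$. So in at least one direction from $z$ it first leaves $P$ through $\alpha$. By (C), on the piece between $z$ and this exit point, its image under $F$ has the same position and velocity at the exit point as the corresponding chord of $\tilde c$. This proves \eqref{F_chords} on $P$.

Every point of $P$ lies on a chord, namely a piece of the ray from $o$. Hence the maps obtained from different lenses agree on overlaps, and define a local isometry $\Omega\to\tilde\Omega$. By \eqref{F_chords}, the map obtained by exchanging the two spacetimes is its inverse.
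\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_riem}]
Parametrize both curves by arc length, and define $\beta$ near $(0,0)$ with $\cos$ and $\sin$ in place of $\cosh$ and $\sinh$. The first variation formula gives $\tilde\beta^2=\beta^2$, and so $\tilde k^2=k^2$. Choose the normals so that $k,\tilde k>0$. Then $\beta$ and $\tilde\beta$ both have the sign of $b-a$, so they are equal.

In Fermi coordinates the metrics are $g=A^{-1}dt^2+dx^2$ and $\tilde g=\tilde A^{-1}dt^2+dx^2$. The first case in the proof of Lemma \ref{lem_jet}, with chords now minimizing length, shows that their jets agree on $x=0$ near the origin. Let $\hat g$ equal $g$ for $x\le0$ and $\tilde g$ for $x\ge0$. The function $\rho=x$ satisfies \eqref{convex}. A nearly tangent $g$-geodesic either stays in $\{x\le0\}$ or crosses $\{x>0\}$ along one short chord. The corresponding $\tilde g$-chord has the same length and end directions. So (S) holds, and Proposition \ref{prop_local} gives the isometry.
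\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sym}]
The data determine the lengths of timelike tangent vectors of $\Sigma$, hence its induced metric. In particular, $h\circ c=\tilde h\circ\tilde c$. There are two cases. Either $h,\tilde h$ are positive definite, $q,\tilde q$ are Lorentzian and the curves are timelike, or $h,\tilde h$ have index one and $q,\tilde q$ are Riemannian. After perturbing and rescaling $\xi$, and reversing both curves if needed, we may assume that $\xi$ is a future unit vector whose projection to $Q$ is a positive multiple of $\dot c(0)$.

Along a geodesic $(z(\tau),y(\tau))$ the momentum $p_i=h_{ij}\dot y^j$ is constant. Put
\[
\mu_p=1+h^{ij}p_ip_j,\qquad q_p=|\mu_p|\,q .
\]
Unit timelike geodesics satisfy $q(\dot z,\dot z)=-\mu_p$. For $p$ near the momentum of $\xi$, the functions $\mu_p$ and $\tilde\mu_p$ are nonzero and of the same sign near $c(0)$ and $\tilde c(0)$. By the Maupertuis--Jacobi principle, the unit timelike geodesics of momentum $p$ project exactly onto the unparametrized geodesics of $q_p$, timelike ones in the Lorentzian case. Since $\II(\xi,\xi)\ne0$, the curve $c$ has nonzero $q_p$-curvature at $c(0)$, and its short $q_p$-chords lie on the side to which $\II(\xi,\xi)$ points.

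Let $a<b$ be near $0$. Lift the $q_p$-chord from $c(a)$ to $c(b)$ to a unit timelike geodesic of momentum $p$ from $(c(a),0)$ to a point $(c(b),y)$. It is future-pointing, as its velocity is close to $\xi$. Let $\ell(a,b,y)$ be the time separation of its ends. Then $\p_y\ell=-p$ by the first variation formula, and the $q_p$-length of the chord is
\[
\int_0^\ell|\mu_p|\,d\tau=|\ell+p\cdot y|.
\]
The function $\ell$ is the same for $\tilde g$. So the $\tilde g$-geodesic between the corresponding points also has momentum $p$, and it projects to the short $\tilde q_p$-chord, which has the same length.

Apply Theorem \ref{thm_main} to a small lens, or Theorem \ref{thm_riem}. We obtain an isometry $F_p$ from $q_p$ to $\tilde q_p$ between one-sided neighborhoods, with $F_p\circ c=\tilde c$. The $\tilde q_p$-curvature of $\tilde c$ at $\tilde c(0)$ is nonzero and continuous in $p$. Thus the side of $\tilde c$ does not depend on $p$ in a small ball.

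The map $F_p^{-1}\circ F_{p'}$ is conformal for $q$, fixes $c$ pointwise and preserves the side. It is therefore the identity near $c(0)$. In the Riemannian case this follows from boundary uniqueness for holomorphic functions. In the Lorentzian case the map preserves each of the two null foliations, hence each leaf that meets $c$, and every nearby point is the intersection of two such leaves.

Choose finitely many $p$ in the ball such that no nonzero polynomial of degree at most two vanishes at all of them. The corresponding $F_p$ equal a single map $F$ on a common one-sided neighborhood. Write $F^*\tilde q=e\,q$ with $e>0$. Then
\[
1+h^{ij}p_ip_j=e\,\big(1+(\tilde h^{ij}\circ F)p_ip_j\big)
\]
for the chosen $p$, and hence for all $p$. Taking $p=0$ gives $e=1$, and then $\tilde h\circ F=h$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADH} L. Andersson, M. Dahl, and R. Howard, \emph{Boundary and lens rigidity of Lorentzian surfaces}, Trans. Amer. Math. Soc. \textbf{348} (1996), 2307--2329.

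\bibitem{BT} M. S. Baouendi and F. Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. \textbf{113} (1981), 387--421.

\bibitem{BMP} J. Bohr, F. Monard, and G. P. Paternain, \emph{Local and global blow downs of transport twistor space}, SIGMA (2026), Paper 045, arXiv:2403.05985.

\bibitem{BP} J. Bohr and G. P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. \textbf{10} (2023), 727--769.

\bibitem{Ch} E. M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem{HT} N. Hanges and F. Treves, \emph{Propagation of holomorphic extendability of CR functions}, Math. Ann. \textbf{263} (1983), 157--177.

\bibitem{LOY} M. Lassas, L. Oksanen, and Y. Yang, \emph{Determination of the spacetime from local time measurements}, Math. Ann. \textbf{365} (2016), 271--307, arXiv:1412.1350.

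\bibitem{LSU} M. Lassas, V. Sharafutdinov, and G. Uhlmann, \emph{Semiglobal boundary rigidity for Riemannian metrics}, Math. Ann. \textbf{325} (2003), 767--793.

\bibitem{LM} C. LeBrun and L. J. Mason, \emph{Zoll manifolds and complex surfaces}, J. Differential Geom. \textbf{61} (2002), 453--535.

\bibitem{ORS} L. Oksanen, Rakesh, and M. Salo, \emph{Semiglobal uniqueness for the Lorentzian Calder\'on problem}, arXiv:2608.13116.

\bibitem{O} B. O'Neill, \emph{Semi-Riemannian geometry with applications to relativity}, Academic Press, 1983.

\bibitem{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. \textbf{161} (2005), 1093--1110.

\bibitem{St1} P. Stefanov, \emph{The Lorentzian scattering rigidity problem and rigidity of stationary metrics}, J. Geom. Anal. \textbf{34} (2024), 267.

\bibitem{St2} P. Stefanov, \emph{Boundary determination and local rigidity of analytic metrics in the Lorentzian scattering rigidity problem}, arXiv:2404.15541.

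\bibitem{SU} P. Stefanov and G. Uhlmann, \emph{Local lens rigidity with incomplete data for a class of non-simple Riemannian manifolds}, J. Differential Geom. \textbf{82} (2009), 383--409.

\bibitem{SUV} P. Stefanov, G. Uhlmann, and A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. \textbf{194} (2021), 1--95.

\bibitem{UV} G. Uhlmann and A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. \textbf{205} (2016), 83--120.

\bibitem{UYZ} G. Uhlmann, Y. Yang, and H. Zhou, \emph{Travel time tomography in stationary spacetimes}, arXiv:2008.00347.

\bibitem{YZ} Y. Yi and Y. Zhang, \emph{Time separation and scattering rigidity for analytic Lorentzian manifolds}, arXiv:2511.00832.

\end{thebibliography}
\end{document}
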